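\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\Hop}{\mathcal H}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\title{The sharp resistivity threshold for Hall-magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition for the local well-posedness of the incompressible Hall-MHD system with fractional resistivity. In the critical case $\eta(-\Delta)^{1/2}$, which had remained open, the system is well-posed in $H^s$, $s>7/2$, near a datum $(u_0,B_0)$ if and only if $s\lambda(B_0)<\eta$. Here $\lambda(B_0)$ is the largest Lyapunov exponent of the magnetic field lines. Generic data violating this inequality have no solution. We also answer the question of Chae, Degond and Liu on the generalized Hall problem: it is well-posed for all data exactly when $\beta>\alpha+1$.
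\end{abstract}

\noindent{\bf Key words:} Hall-MHD, critical resistivity, well-posedness, non-existence, Lyapunov exponent

\medskip
\noindent{\bf AMS Subject classification:} 35Q35, 76W05, 35R25, 35S50

\section{Introduction}

This paper determines how much magnetic diffusion is needed to solve the incompressible Hall-MHD system. The Hall term plays a central part in models of magnetic reconnection; see \cite{ADFL} for its derivation and for weak solutions. It is quasilinear and of second order, and it is not clear a priori what can control it. Chae, Degond and Liu \cite{CDL} showed that a Laplacian is enough. They also introduced a generalized Hall problem, with a nonlinearity of order $\alpha+2$ and a diffusion of order $\beta$. They noted that their method covers $\beta\ge\alpha+2$, and left the range $\beta<\alpha+2$ as an open problem \cite[Remark 3.1]{CDL}.

Later work concerns the physical case $\alpha=0$. Chae, Wan and Wu \cite{CWW} proved local well-posedness for $\beta>1$, and Dai \cite{Dai} lowered the regularity of the data. Without resistivity, Chae and Weng \cite{CW} found singularities, and Jeong and Oh \cite{JO1,JO2} proved ill-posedness by means of wave packets which degenerate near a surface where the field vanishes. The method of \cite{JO1} also applies to $\beta<1$ on suitable periodic or partially periodic domains. For $\beta=1$, small data can be handled \cite{ZZ}, but the question of well-posedness for large data is recorded as open in \cite{YZ,Zhu}.

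We settle all values of $\alpha\ge0$ and $\beta>0$ in $\R^3$. At the critical value $\beta=\alpha+1$ the answer is decided by the dynamics of the magnetic field lines. Some arbitrarily large fields are harmless, while a single saddle point destroys well-posedness in all sufficiently high Sobolev spaces. The results are stated in section \ref{sec:main}. Theorem \ref{thm:wp} gives well-posedness under an explicit condition. Theorem \ref{thm:ip} gives norm inflation whenever that condition fails, including the case of equality. Theorem \ref{thm:generic} shows that solutions then generically do not exist. The proofs are in section \ref{sec:proof}.

The mechanism is the following. A short wave whose fronts contain the magnetic field travels along a field line, and its wave vector is carried by the linearized field-line flow. If time is measured by the parameter $\tau$ of this flow, the frequency can grow like $e^{\lambda\tau}$. When $\beta=\alpha+1$, the resistivity damps the wave by exactly $e^{-\eta\tau}$, whatever its frequency. The comparison of these two rates gives the criterion. It also shows why the sheared fields of \cite{JO1} cannot decide the critical case: they produce only linear growth in $\tau$.

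Several of our tools are borrowed. The Hamiltonian of the Hall term and its rays were studied by Jeong and Oh \cite{JO1,JO3}. Weights built along rays go back to Doi \cite{Doi}, and were used for hyperbolic flows by Faure and Sj\"ostrand \cite{FS}. The transport of high-frequency energy for systems follows the ideas of \cite{GMMP}. A link between short waves and Lyapunov exponents was found for the Euler equations by Vishik \cite{Vishik}.

Our results are local in time. They do not decide whether large smooth solutions of the system with a full Laplacian can blow up.

\section{Statement of the main results}\label{sec:main}

Let $\Lambda=(-\Delta)^{1/2}$, $\beta>0$, $\eta>0$ and $\nu\ge0$. We study in $\R^3$ the viscous or inviscid Hall-MHD system
\begin{align}
&\partial_tu+u\cdot\nabla u+\nabla\pi=(\nabla\times B)\times B+\nu\Delta u,\label{eq:u}\\
&\partial_tB-\nabla\times(u\times B)+\nabla\times((\nabla\times B)\times B)=-\eta\Lambda^\beta B,\label{eq:B}\\
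&\nabla\cdot u=\nabla\cdot B=0,\label{eq:div}
\end{align}
and, for $\alpha\ge0$, the generalized Hall problem of \cite{CDL},
\begin{equation}\label{eq:gen}
\partial_tB+\nabla\times((\Lambda^\alpha\nabla\times B)\times B)=-\eta\Lambda^\beta B,\qquad\nabla\cdot B=0.
\end{equation}
The two are treated together. For \eqref{eq:u}--\eqref{eq:div} we put $\alpha=0$ and $U=(u,B)$. For \eqref{eq:gen} we put $u=0$ and $U=B$. Throughout,
\[
s>\tfrac72+2\alpha,\qquad\sigma=s-\tfrac\alpha2 .
\]
We write $\|\cdot\|_r$ for the $H^r$ norm and $\X^s$ for the space of real divergence-free $U\in H^s$. A \emph{solution} on $[0,T]$ is a distributional solution in $L^\infty(0,T;\X^s)$. It is Lipschitz in time with values in a lower Sobolev space, so its initial value is well defined.

For a time-independent field $B\in H^s$, let $\Phi^\tau$ be the flow of $dx/d\tau=B(x)$. The largest Lyapunov exponent of the field lines, in either direction, is
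\begin{equation}\label{eq:lambda}
\lambda(B)=\lim_{\tau\to\infty}\frac1\tau\log\,\sup_{x\in\R^3}\max\big(\|D\Phi^{\tau}(x)\|,\|D\Phi^{-\tau}(x)\|\big).
\end{equation}
The limit exists by subadditivity. We have $0\le\lambda(B)\le\|\nabla B\|_{L^\infty}$ and $\lambda(cB)=c\lambda(B)$ for $c>0$. The condition for well-posedness is
\begin{equation}\label{eq:W}
\beta>\alpha+1,\qquad\text{or}\qquad\beta=\alpha+1\ \text{ and }\ \sigma\lambda(B_0)<\eta .
\end{equation}

\begin{theorem}\label{thm:wp}
Let $U_0\in\X^s$ satisfy \eqref{eq:W}. There are $T>0$ and a neighborhood $\mathcal U$ of $U_0$ in $\X^s$ such that every datum in $\mathcal U$ has a unique solution on $[0,T]$. The solution belongs to $C([0,T];\X^s)$, and the solution map is continuous from $\mathcal U$ into this space.
\end{theorem}

\noindent The converse holds in a strong form.

\begin{theorem}\label{thm:ip}
Let $U_0\in\X^s$ violate \eqref{eq:W}. For every $\varepsilon>0$ there is a datum $U_1\in\X^s\cap C_c^\infty$ with $\|U_1-U_0\|_s<\varepsilon$ which has no solution on $[0,\varepsilon]$ satisfying
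\[
\|U\|_{L^\infty(0,\varepsilon;H^s)}\le1/\varepsilon .
\]
\end{theorem}

\noindent In particular, Hall-MHD with resistivity $\eta(-\Delta)^{1/2}$ is locally well-posed in $H^s$ near $(u_0,B_0)$ if and only if
\[
s\,\lambda(B_0)<\eta .
\]
Neither the velocity nor the viscosity enters this condition. Our last theorem shows that, generically, \eqref{eq:W} decides existence itself.

\begin{theorem}\label{thm:generic}
There is a meager set $\mathcal M\subset\X^s$ such that a datum $U_0\in\X^s\setminus\mathcal M$ has a solution on some time interval if and only if it satisfies \eqref{eq:W}.
\end{theorem}

\begin{remark}\label{rem:ex}
{\rm In the critical case, both alternatives occur on nonempty open sets.

(i) If $B_0(x_0)=0$, then $D\Phi^\tau(x_0)=e^{\tau\nabla B_0(x_0)}$. Hence $\lambda(B_0)\ge|\re\mu|$ for each eigenvalue $\mu$ of $\nabla B_0(x_0)$. Nondegenerate zeros persist under perturbation, so the data violating \eqref{eq:W} contain an open set. An example is $c\,\nabla\times(\chi(x)\,x_3(-x_2,x_1,0))$, with $\chi\in C_c^\infty$ equal to $1$ near the origin. For it, $\lambda\ge2c$. However small $c>0$ is, well-posedness fails near this field once $2c\sigma\ge\eta$.

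(ii) For an axisymmetric toroidal field $B_0=B^\theta(r,z)e_\theta$, the map $\Phi^\tau$ is a differential rotation and $\|D\Phi^\tau\|\le C(1+|\tau|)$. So $\lambda(B_0)=0$, and Theorem \ref{thm:wp} applies near such a field of any size, without symmetry of the perturbations.}
\end{remark}

\begin{remark}
{\rm Thus \eqref{eq:gen} is well-posed for all data in $\X^s$ exactly when $\beta>\alpha+1$, which answers the question in \cite{CDL}. We have not tried to minimize $s$. The norm inflation of Theorem \ref{thm:ip} occurs for smooth data. The non-existence in Theorem \ref{thm:generic} concerns generic $H^s$ data, and we do not claim it for $C^\infty$ data.}
\end{remark}

\section{Proofs of the main results}\label{sec:proof}

We begin with the geometry of rays. For a divergence-free $B\in H^s$, set
\[
p_B(x,\xi)=|\xi|^{\alpha+1}B(x)\cdot\xi,\qquad\{p,a\}=\partial_\xi p\cdot\partial_xa-\partial_xp\cdot\partial_\xi a .
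\]
Since $s>7/2$, the field $B$ and its first two derivatives are bounded and uniformly continuous, and tend to zero at infinity.

\begin{lemma}\label{lem:rays}
{\rm(i)} For each $\delta>0$ there is $\phi\in C^\infty(\R^3\times S^2)$, bounded with all its derivatives, such that $\ell=\log|\xi|+\phi(x,\xi/|\xi|)$ satisfies
\[
|\{p_B,\ell\}|\le(\lambda(B)+\delta)|\xi|^{\alpha+1}.
\]
{\rm(ii)} Let $0\le\eta_*<\sigma\lambda(B)$ and $G>0$. For one of the two signs, the Hamiltonian $\pm p_B$ has a trajectory $(x(t),\xi(t))$, $0\le t\le t_1$, on which $p_B\ne0$ and
\begin{equation}\label{eq:gain}
|\xi(0)|=1,\qquad|\xi(t_1)|^\sigma\exp\Big(-\eta_*\int_0^{t_1}|\xi(t)|^{\alpha+1}dt\Big)>G .
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Put $\omega=\xi/|\xi|$, $q=B\cdot\omega$ and $f=-\omega\cdot(\omega\cdot\nabla)B$. In the time $\tau$ defined by $d\tau=|\xi|^{\alpha+1}dt$, Hamilton's equations for $p_B$ are the case $\gamma=\alpha+1$ of
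\[
x'=B+\gamma q\,\omega,\qquad\xi_j'=-\partial_jB\cdot\xi .
\]
For every $\gamma\ge0$, this system induces a complete $C^1$ flow $X_\gamma^\tau$ on $\R^3\times S^2$. Along it,
\begin{equation}\label{eq:q}
(\log|\xi|)'=f,\qquad q'=-(\gamma+1)fq .
\end{equation}
Consider
\[
\lambda_\gamma=\lim_{L\to\infty}\ \sup_{x,\omega}\Big|\frac1L\int_0^Lf\circ X_\gamma^\tau\,d\tau\Big| .
\]
For $\gamma=0$ we have $\xi(\tau)=D\Phi^\tau(x)^{-T}\xi(0)$. The extreme singular values of this matrix are $\|D\Phi^{-\tau}(\Phi^\tau x)\|$ and $\|D\Phi^\tau(x)\|^{-1}$. Hence $\lambda_0=\lambda(B)$.

We claim that $\lambda_\gamma$ does not depend on $\gamma$. Compactify $\R^3\times S^2$ by one point. The flow extends continuously with this point fixed, and $f$ and $q$ extend continuously by zero. By the Krylov--Bogolyubov argument and ergodic decomposition, $\lambda_\gamma$ is the maximum of $|\int f\,d\mu|$ over the ergodic invariant probability measures $\mu$. The set $\Sigma=\{q=0\}$ is invariant by \eqref{eq:q}, so $\mu(\Sigma)$ is $0$ or $1$. Outside $\Sigma$,
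\[
\int_0^Lf\circ X_\gamma^\tau\,d\tau=-\frac1{\gamma+1}\log\frac{|q\circ X_\gamma^L|}{|q|}.
\]
If $\mu(\Sigma)=0$, Poincar\'e recurrence shows that, for $\mu$-almost every point, the right side is bounded along a sequence $L\to\infty$. Birkhoff's theorem then gives $\int f\,d\mu=0$. So only measures on $\Sigma$ matter, and on $\Sigma$ the flow is independent of $\gamma$. This proves that $\lambda_\gamma=\lambda(B)$.

Now let $\gamma=\alpha+1$, and write $X$ for the generator of the flow. The function
\[
\phi=\frac1L\int_0^L(L-\tau)\,f\circ X^\tau d\tau\qquad\text{satisfies}\qquad f+X\phi=\frac1L\int_0^Lf\circ X^\tau d\tau .
\]
For large $L$, the last expression is at most $\lambda(B)+\delta/2$ in absolute value. The function $\phi$ and its first derivatives are bounded and uniformly continuous. We may therefore mollify it, at the cost of another $\delta/2$. Since $\{p_B,\ell\}=|\xi|^{\alpha+1}(f+X\phi)$, this proves (i).

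For (ii), choose $\lambda'$ with $\eta_*/\sigma<\lambda'<\lambda(B)$. For all large $L$ there is a trajectory with $|\int_0^Lf\,d\tau|>\lambda'L$. At some point of it $\nabla B\ne0$, so arbitrarily close to that point there are points where $q\ne0$. By continuity and \eqref{eq:q}, we may assume that $q\ne0$ on the whole trajectory. If the integral is negative, we run the trajectory backwards, which replaces $p_B$ by $-p_B$. We normalize $|\xi(0)|=1$ by homogeneity. The product in \eqref{eq:gain} then exceeds $e^{(\sigma\lambda'-\eta_*)L}$, which is larger than $G$ for large $L$. \qed

We next recall the paradifferential calculus that we need; see \cite[Chapters 5 and 6]{Met} or \cite[Section 3]{ABZ}. For $j\in\{0,1,2\}$, the class $\Gamma^m_j$ consists of the matrix symbols satisfying
\[
\|\partial_\xi^\kappa a(\cdot,\xi)\|_{W^{j,\infty}}\le C_\kappa|\xi|^{m-|\kappa|},\qquad|\xi|\ge\tfrac12,
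\]
for all multi-indices $\kappa$. The associated operator $T_a$ is chosen to annihilate the frequencies $|\xi|\le1$. An operator has \emph{order} $m$ if it maps $H^{r+m}$ to $H^r$ for all $r$. The bounds below depend on finitely many seminorms of the symbols. The $L^2$ product $\langle\cdot,\cdot\rangle$ is linear in its first argument.

\begin{itemize}
\item[(P1)] If $a\in\Gamma^m_0$, then $T_a$ has order $m$.
\item[(P2)] Let $a\in\Gamma^m_j$ and $c\in\Gamma^{m'}_j$. If $j=1$, then $T_aT_c-T_{ac}$ has order $m+m'-1$ and $T_a^*-T_{a^*}$ has order $m-1$. If $j=2$, these orders drop by one more when $ac$ and $a^*$ are replaced by $ac-i\partial_\xi a\cdot\partial_xc$ and $a^*-i\partial_\xi\cdot\partial_xa^*$.
\item[(P3)] The remainder $R(f,g)=fg-T_fg-T_gf$ satisfies $\|R(f,g)\|_{r+1}\le C\|f\|_{W^{1,\infty}}\|g\|_r$ for $r\ge0$.
\item[(P4)] If $a\in\Gamma^m_1$ is Hermitian and $a\ge c|\xi|^m$ with $c>0$, then
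\[
\re\langle T_ag,g\rangle\ge\tfrac c2\|g\|_{m/2}^2-C\|g\|_{(m-1)/2}^2 .
\]
\end{itemize}
Fact (P4) follows from (P2) by taking a square root. The Fourier multipliers used below agree with the operators $T$ of their symbols up to order $-\infty$. If $a\in S^m_{1,0}$ is real and scalar, its Weyl quantization $a^w$ is self-adjoint. It equals $T_{a+a_1}$ up to order $m-2$, where $a_1\in S^{m-1}_{1,0}$ is scalar.

We now put the equations in paradifferential form. Let $\|U(t)\|_s\le K$, and let
\[
v=u-\Lambda^\alpha\nabla\times B
\]
be the electron velocity. Then $u$ and $B$ are bounded in $W^{2,\infty}$, and $v$ in $W^{1,\infty}$, by $CK$. Write $[f]$ for the matrix of the map $c\mapsto f\times c$, and $\mathbb P$ for the Leray projector. Put
\[
N(f,g)=\sum_j\big(T_{f_j}\partial_jg+T_{\partial_jf}g_j+R(\partial_jf,g_j)\big),
\]
so that $N(f,f)=f\cdot\nabla f$. Consider the linear system for $\tilde U$,
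\begin{equation}\label{eq:lin}
\begin{split}
\partial_t\tilde u&=\mathbb P\big(N(B,\tilde B)-N(u,\tilde u)\big)+\nu\Delta\tilde u,\\
\partial_t\tilde B&=\nabla\times\big(T_{[v]}\tilde B+R([v],\tilde B)-T_{[B]}(\tilde u-\Lambda^\alpha\nabla\times\tilde B)\big)-\eta\Lambda^\beta\tilde B .
\end{split}
\end{equation}
For \eqref{eq:gen}, the first equation is omitted and $\tilde u=0$. The system preserves the divergence-free condition, and $U$ is a solution exactly when $\tilde U=U$ solves \eqref{eq:lin}.

Let $\Lambda_1$ be a Fourier multiplier whose symbol is smooth, positive, radial, and equal to $|\xi|$ for $|\xi|\ge1/2$. Set $b=\Lambda_1^{\alpha/2}\tilde B$ and $y=(\tilde u,b)$. For divergence-free $g$, the Leibniz rule gives, up to operators of order $0$ applied to $g$,
\[
\nabla\times T_{[f]}g=-T_f\cdot\nabla g,\qquad\mathbb P\,T_f\cdot\nabla g=T_f\cdot\nabla g .
\]
By (P1)--(P3), system \eqref{eq:lin} therefore becomes
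\begin{equation}\label{eq:y}
\partial_ty=(0,\Hop b)+\mathcal Ky-(\nu\Lambda^2\tilde u,\ \eta\Lambda^\beta b)+\mathcal Ry .
\end{equation}
Here $\mathcal R$ is bounded on $H^r$ for every $r\ge0$, and
\[
\Hop=D\,T_{[B]}\,D,\quad D=\Lambda_1^{\alpha/2}\nabla\times,\qquad
\mathcal K=T_{i\mathsf k},\quad\mathsf k=\begin{pmatrix}-u\cdot\xi&B\cdot\xi\\B\cdot\xi&-v\cdot\xi\end{pmatrix}.
\]
For \eqref{eq:gen}, only the last entry of $\mathsf k$ is kept.

The matrix $\Theta(\xi)=i[\xi]/|\xi|$ is Hermitian. Its square is the orthogonal projector $P(\xi)$ onto $\xi^\perp$. From $[\xi][B][\xi]=-(B\cdot\xi)[\xi]$ and (P2) we obtain, with $p=p_{B(t)}$,
\begin{equation}\label{eq:H}
\Hop=T_{-ip\Theta}+T_{\mathsf h_1}+(\text{order }\alpha),\qquad\Hop+\Hop^*\ \text{ has order }\alpha .
\end{equation}
The symbol $\mathsf h_1\in\Gamma_1^{\alpha+1}$ is linear in $\nabla B$ and homogeneous in $\xi$. The second assertion holds because $D$ is self-adjoint and $T_{[B]}+T_{[B]}^*$ has order $-2$.

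The following identity is the basis of both the positive and the negative results.

\begin{proposition}\label{prop:comm}
Let $a\in S^m_{1,0}$ be real and scalar, and let $A=a^w$. If $b$ is divergence-free, then
\begin{align}
2\re\langle A\Hop b,b\rangle&=\re\langle T_{\{p,a\}\Theta}\,b,b\rangle+O\big(\|b\|^2_{(m+\alpha)/2}\big),\label{eq:comm}\\
\re\langle A\mathcal Ky,y\rangle&=O\big(\|y\|_{m/2}^2\big).\label{eq:K}
\end{align}
The constants depend only on $K$ and on finitely many seminorms of $a$.
\end{proposition}

\noindent{\bf Proof.} We have $A\Hop+\Hop^*A=[A,\Hop]+(\Hop+\Hop^*)A$, and the last term has order $m+\alpha$. Since $a$ and $a_1$ are scalar, the commutators involving $a_1$ or $\mathsf h_1$ also have order $m+\alpha$. By (P2), the rest of $[A,\Hop]$ is, up to that order, the operator with symbol
\[
\tfrac1i\{a,-ip\Theta\}=\{p,a\}\Theta+p\sum_j\partial_{x_j}a\ \partial_{\xi_j}\Theta .
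\]
As $b=P(-i\nabla)b$, we may multiply this symbol by $P$ on both sides, with an error of order $m+\alpha$. Now $\partial_{\xi_j}\Theta=i[e_j-\omega_j\omega]/|\xi|$, where $\omega=\xi/|\xi|$. The vector $e_j-\omega_j\omega$ is orthogonal to $\xi$, so this matrix sends $\xi^\perp$ into the span of $\xi$. Thus $P\,\partial_{\xi_j}\Theta\,P=0$, which proves \eqref{eq:comm}. Finally, $\mathsf k\in\Gamma^1_1$ is real and symmetric, so $A\mathcal K+\mathcal K^*A$ has order $m$. This is \eqref{eq:K}. \qed

Fix $k=2\alpha+\beta+4$. We regularize the equations by adding $-\epsilon\Lambda^k$, $0<\epsilon\le1$, to the right side of each of them.

\begin{proposition}\label{prop:apriori}
Let $U_0\in\X^s$ satisfy \eqref{eq:W}. There are $\delta_0,\theta>0$ and $C_0\ge1$ with the following property. Suppose that $U\in C([0,T];\X^s)$ satisfies
\[
\|U(t)\|_s\le K,\qquad\|B(t)-B_0\|_{C^1}\le\delta_0\qquad(0\le t\le T).
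\]
Then the divergence-free solutions of the regularized system \eqref{eq:lin} satisfy
\begin{equation}\label{eq:apriori}
\|\tilde U(t)\|_r\le C_0e^{C(K)t}\|\tilde U(0)\|_r,\qquad r\in\{s,s+\theta\},
\end{equation}
uniformly in $\epsilon$.
\end{proposition}

\noindent{\bf Proof.} First let $\beta=\alpha+1$. Choose $\theta,\delta>0$ such that $(\sigma+\theta)(\lambda(B_0)+2\delta)<\eta$. Let $\ell$ be given by Lemma \ref{lem:rays}(i) for $B_0$. The bracket $\{p_B,\ell\}$ is linear in $(B,\nabla B)$. Hence, for $\delta_0$ small,
\[
|\{p_{B(t)},\ell\}|\le(\lambda(B_0)+2\delta)|\xi|^\beta .
\]
Put $\rho=r-\alpha/2$ and $a=\chi(\xi)e^{2\rho\ell}+C_1$, where $\chi\ge0$ is smooth, vanishes near $0$, and equals $1$ for $|\xi|\ge1/2$. By (P4) and interpolation, we can fix $C_1$ so that
\[
E=\langle a^wy,y\rangle
\]
is equivalent to $\|y\|_\rho^2$, and so to $\|\tilde U\|_r^2$. The constants in this equivalence do not depend on $K$.

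Since $\|\Theta\|\le1$ and $\rho\le\sigma+\theta$, there is $c>0$ such that
\[
2\eta|\xi|^\beta a-\{p,a\}\Theta\ \ge\ 2c\,|\xi|^{2\rho+\beta}\qquad(|\xi|\ge\tfrac12).
\]
Use \eqref{eq:comm}, (P2) and (P4), and note that $\alpha=\beta-1$. We find that the Hall and resistive terms contribute to $dE/dt$ at most
\[
-c\|b\|_{\rho+\beta/2}^2+C(K)\|b\|^2_{\rho+(\beta-1)/2}\ \le\ C(K)\|b\|_\rho^2 .
\]
The terms with $\mathcal K$ and $\mathcal R$ contribute at most $C(K)\|y\|_\rho^2$. By (P4) and interpolation, the viscous and regularizing terms contribute at most $C\|y\|_\rho^2$, uniformly in $\epsilon$. So $dE/dt\le C(K)E$, which gives \eqref{eq:apriori}. The computation is legitimate because, for $\epsilon>0$, the solution lies in $L^2_tH^{r+k/2}$ and its time derivative in $L^2_tH^{r-k/2}$.

If $\beta>\alpha+1$, take $\delta_0=\theta=1$ and $a=(1+|\xi|^2)^\rho$. By \eqref{eq:comm}, the Hall term is $O(\|b\|^2_{\rho+(\alpha+1)/2})$. Interpolation absorbs it into the resistive term, and we conclude as before. \qed

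Differences of solutions can be estimated at the energy level for all values of the parameters.

\begin{lemma}\label{lem:diff}
If $U_1$ and $U_2$ are solutions on $[0,T]$, bounded by $K$ in $H^s$, then
\[
\|U_1(t)-U_2(t)\|_{\alpha/2}\le Ce^{C(K)t}\|U_1(0)-U_2(0)\|_{\alpha/2}.
\]
\end{lemma}

\noindent{\bf Proof.} Put $d=B_1-B_2$ and $z=u_1-u_2$. Then
\[
\partial_td=\nabla\times\big((z-\Lambda^\alpha\nabla\times d)\times B_1\big)+d\cdot\nabla v_2-v_2\cdot\nabla d-\eta\Lambda^\beta d .
\]
Pair this with $\Lambda^\alpha d$, using a Fourier cutoff to justify the sign of the last term. The Hall term vanishes, because $(c\times B_1)\cdot c=0$ for $c=\Lambda^\alpha\nabla\times d$. For $\gamma=\alpha/2$ we have
\[
\big||\xi|^\gamma-|\zeta|^\gamma\big|\,|\zeta|\le C|\xi-\zeta|\,\big(|\zeta|^\gamma+|\xi-\zeta|^\gamma\big).
\]
Also $(1+|\xi|)^{1+\gamma}\hat v_2\in L^1$, since $s-\alpha-1>\frac52+\gamma$. By Young's inequality, $[\Lambda^\gamma,v_2\cdot\nabla]d$ and $\Lambda^\gamma(d\cdot\nabla v_2)$ are bounded in $L^2$ by $C(K)\|d\|_\gamma$. As $v_2$ is divergence-free, the two terms containing it contribute $O(\|d\|_\gamma^2)$.

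For Hall-MHD, $\gamma=0$, and we add the $L^2$ identity for $z$. The terms $\langle\nabla\times(z\times B_1),d\rangle$ and $\langle(\nabla\times d)\times B_1,z\rangle$ cancel. The others are at most $C(K)(\|z\|_0^2+\|d\|_0^2)$.

For $\alpha>0$, we add the squared $L^2$ norm of the part of $d$ with frequencies $|\xi|\le1$. Its derivative is at most $C(K)\|d\|_0^2$, as one sees by moving all derivatives off $d$. Gronwall's lemma finishes the proof in both cases. \qed

\noindent{\bf Proof of Theorem \ref{thm:wp}.} The nonlinear terms are locally Lipschitz from $H^s$ to $H^{s-\alpha-2}$. So the regularized nonlinear system is semilinear parabolic. It has a unique solution $U^\epsilon\in C_t\X^s$, which persists as long as its $H^s$ norm is bounded.

Let $K=2C_0(\|U_0\|_s+1)$. While $\|U^\epsilon\|_s\le K$, the equations give $\|\partial_tU^\epsilon\|_{s-k}\le C(K)$. By interpolation,
\begin{equation}\label{eq:holder}
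\|B^\epsilon(t)-B^\epsilon(0)\|_{C^1}\le C(K)\,t^{\kappa}\quad\text{for some }\kappa>0 .
\end{equation}
Choose a ball $\mathcal U$ around $U_0$, of radius less than $1$, in which the magnetic fields are within $\delta_0/2$ of $B_0$ in $C^1$. Choose $T$ so small that $C(K)T^\kappa\le\delta_0/2$ and $e^{C(K)T}<2$. Apply Proposition \ref{prop:apriori} with $\tilde U=U^\epsilon$. A continuity argument shows that $U^\epsilon$ exists on $[0,T]$ and is bounded by $K$, for all data in $\mathcal U$ and all $\epsilon$.

Let $\Pi_{>M}$ be the projection onto the frequencies $|\xi|>M$. Split the datum at frequency $M\ge1$, and solve the regularized system \eqref{eq:lin}, with coefficients $U^\epsilon$, for each piece. We apply \eqref{eq:apriori} with $r=s+\theta$ to the low-frequency piece and with $r=s$ to the other. This gives, for all $M'\ge1$,
\begin{equation}\label{eq:tail}
\sup_{t\le T}\|\Pi_{>M'}U^\epsilon(t)\|_s\le C(M/M')^\theta\|U(0)\|_s+C\|\Pi_{>M}U(0)\|_s .
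\end{equation}

As $\epsilon\to0$, a subsequence converges weakly-$*$ in $L^\infty H^s$, and strongly in $C_tH^{r}_{\rm loc}$ for $r<s$, to a solution $U$. It is unique by Lemma \ref{lem:diff}, and it satisfies \eqref{eq:tail}. Since $U$ is continuous in $H^{s-k}$ and has uniformly small high-frequency tails in $H^s$, it is continuous in $H^s$. For a convergent sequence of data, the tails in \eqref{eq:tail} are uniformly small, and the solutions converge in $C_tH^{\alpha/2}$ by Lemma \ref{lem:diff}. Hence they converge in $C_tH^s$. \qed

We turn to ill-posedness. From now on $\beta\le\alpha+1$, and we set
\[
\eta_*=\eta\ \text{ if }\beta=\alpha+1,\qquad\eta_*=0\ \text{ if }\beta<\alpha+1 .
\]
The matrices $P_\pm=\frac12(P\pm\Theta)$ are orthogonal projectors, with $P_++P_-=P$ and $\Theta P_\pm=\pm P_\pm$. We use the same letters for the corresponding Fourier multipliers. For a symbol $e$ with compact support in $\{\xi\ne0\}$ and $0<h\le1$, put
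\[
e_h(x,\xi)=h^{-2\sigma}e(x,h\xi).
\]
The next proposition says that, for \emph{any} bounded family of solutions of the nonlinear problem, the energy of each polarization at frequency $1/h$ follows the rays.

\begin{proposition}\label{prop:transport}
Let $B_0\in C_c^\infty$ be divergence-free, and let $p_0=p_{B_0}$. Let $U^h$, $h\to0$, be solutions on a common interval, bounded in $L^\infty H^s$, with $B^h(0)\to B_0$ in $C^1$. Fix a sign. Let $a(t,x,\xi)$ be real, smooth and compactly supported in $[0,t_1]\times\{p_0\ne0\}$, and suppose that
\begin{equation}\label{eq:a}
\partial_ta\pm\{p_0,a\}=2\eta_*|\xi|^{\alpha+1}a .
\end{equation}
Define
\[
b_\pm(t)=P_\pm\Lambda_1^{\alpha/2}B^h(h^{\alpha+1}t),\qquad Q(t)=\langle a_h^w(t)\,b_\pm(t),b_\pm(t)\rangle .
\]
Then $Q(t_1)-Q(0)\to0$ as $h\to0$.
\end{proposition}

\noindent{\bf Proof.} We treat the sign $+$; the other is identical. The function $y=(u^h,\Lambda_1^{\alpha/2}B^h)$ solves \eqref{eq:y} and is bounded in $H^\sigma$. All fields are evaluated at the time $h^{\alpha+1}t$. As in \eqref{eq:holder},
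\begin{equation}\label{eq:frozen}
\sup_{0\le t\le t_1}\|B^h(h^{\alpha+1}t)-B_0\|_{C^1}\to0 .
\end{equation}
For every real $j$, the family $h^je_h$ is bounded in the symbol class of order $2\sigma-j$. Consequently, each gain of one order in (P2) or in Proposition \ref{prop:comm} produces a factor $h$. We write $(e;g)=\langle T_{e_h}g,b_+\rangle$, which is bounded when $g$ is bounded in $H^\sigma$.

Let $A=a_h^w$. For fixed $h$ this operator is smoothing, so $Q$ is Lipschitz. By \eqref{eq:y},
\begin{equation}\label{eq:dQ}
\begin{split}
Q'={}&\re(\partial_ta;b_+)+2h^{\alpha+1}\re\big\langle AP_+\big(\Hop b_++\Hop b_-\\
&\quad-T_v\cdot\nabla b+T_B\cdot\nabla u-\eta\Lambda^\beta b\big),b_+\big\rangle+O(h).
\end{split}
\end{equation}
We examine the five terms in the bracket.

In the first, write $AP_+=P_+A+[A,P_+]$. The principal symbol of $P_+[A,P_+]\Hop P_+$ vanishes, since $P_+(\partial_\xi P_+)P_+=0$ and $\Theta P_+=P_+$. So the commutator contributes $O(h)$. By \eqref{eq:comm}, the first term is $\re(\{p,a\};b_+)+O(h)$.

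In the third term, $[P_+,T_v\cdot\nabla]$ has order $0$ and $T_v\cdot\nabla$ is skew-adjoint up to order $0$. This term is therefore $O(h)$. The fifth term is
\[
-2\eta h^{\alpha+1-\beta}\re(|\xi|^\beta a;b_+)+O(h)=-2\eta_*\re(|\xi|^{\alpha+1}a;b_+)+o(1).
\]

For the second term, $P_+\Theta P_-=0$. By \eqref{eq:H} and (P2), $P_+\Hop P_-$ equals, up to order $\alpha$, a paradifferential operator whose symbol is linear in $\nabla B$ and homogeneous of degree $\alpha+1$. The fourth term is present only for Hall-MHD, where $\alpha=0$, and its symbol is linear in $B$ and of degree $1$.

By (P1) and \eqref{eq:frozen}, we can replace $B$ by $B_0$ in all these symbols, with an error $o(1)$. Equation \eqref{eq:a} then reduces \eqref{eq:dQ} to
\begin{equation}\label{eq:cross}
Q'=\re(e_1;b_-)+\re(e_2;u)+o(1),
\end{equation}
uniformly on $[0,t_1]$. Here $e_1$ and $e_2$ are smooth matrix symbols, independent of $h$ and supported in the support of $a$.

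It remains to show that these two terms vanish on average. By \eqref{eq:y} and \eqref{eq:H}, in the original time variable, $\partial_tb_\pm=\mp iT_pb_\pm$ up to an operator of order $\alpha+1$ applied to $y$. For Hall-MHD, $\partial_tu=\nu\Delta u$ up to an operator of order $1$ applied to $y$. Hence, for every smooth matrix symbol $c$ supported in the support of $a$,
\begin{align*}
h\frac d{dt}(c;b_-)&=(2ip_0\,c;\,b_-)+o(1),\\
h\frac d{dt}(c;u)&=\big((ip_0-\nu|\xi|^2)c;\,u\big)+o(1).
\end{align*}
The integrals of the left sides over $[0,t_1]$ are $O(h)$. Since $p_0\ne0$ on the support of $a$, we may take $c=e_1/(2ip_0)$ in the first identity and $c=e_2/(ip_0-\nu|\xi|^2)$ in the second. It follows that the integral of \eqref{eq:cross} tends to zero. \qed

\noindent{\bf Proof of Theorem \ref{thm:ip}.} After changing $U_0$ by less than $\varepsilon/4$, we may assume that $\sigma\lambda(B_0)>\eta_*$. Indeed, if $\beta=\alpha+1$, we multiply $B_0$ by a constant slightly larger than $1$. If $\beta<\alpha+1$, we approximate $B_0$ by a divergence-free field in $C_c^\infty$. We then add, outside its support, a translate of the field in Remark \ref{rem:ex}(i) with $c$ small.

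There is a constant $K$, depending only on $\varepsilon$, $s$ and $\alpha$, such that $\|B\|_s\le1/\varepsilon$ implies $\|\Lambda_1^{\alpha/2}B\|_\sigma\le K$. Apply Lemma \ref{lem:rays}(ii) with $G=8K/\varepsilon$. Its conclusion is stable under small $C^2$ perturbations of $B_0$. After a further change of less than $\varepsilon/4$, we may therefore also assume that $U_0\in C_c^\infty$.

Let $(x(t),\xi(t))$ be the resulting trajectory of $\pm p_0$, and let $(x_0,\xi_0)$ be its initial point. Choose a unit vector $\mathbf e\in\mathbb C^3$ with $\Theta(\xi_0)\mathbf e=\pm\mathbf e$, and a real $\chi\in C_c^\infty$ with $\|\chi\|_0=1$. Set
\[
\varphi_h=h^{-3/4}\chi\Big(\frac{x-x_0}{\sqrt h}\Big)e^{ix\cdot\xi_0/h},\qquad W^h=\frac\varepsilon2\,h^{s+1}\,\nabla\times\re(\varphi_h\mathbf e).
\]
Then $W^h\in C_c^\infty$ is divergence-free, and
\[
W^h=\pm\frac\varepsilon2h^s\re(\varphi_h\mathbf e)+o(1)\quad\text{in }H^s .
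\]
In particular $\|W^h\|_s\to\varepsilon/(2\sqrt2)$, while $W^h\to0$ in $C^1$. For small $h$, the datum $(u_0,B_0+W^h)$ is within $\varepsilon$ of the original one.

Suppose that the theorem is false. Then each of these data has a solution $U^h$ on $[0,\varepsilon]$ which is bounded by $1/\varepsilon$. Let $\chi_1(x,\xi)$ be smooth, with $0\le\chi_1\le1$, equal to $1$ at $(x(t_1),\xi(t_1))$ and supported in a small neighborhood of that point. Solve \eqref{eq:a} backwards from $a(t_1)=|\xi|^{2\sigma}\chi_1$ by characteristics. The solution is smooth and nonnegative. Since $p_0$ is conserved along characteristics, it is compactly supported in $\{p_0\ne0\}$. By \eqref{eq:gain},
\[
a(0,x_0,\xi_0)>G^2 .
\]

We use two standard facts about the operators $c^w(x,-ih\nabla)$ with $c\in C_c^\infty$ \cite[Section 5.1]{Zw}. Their norm on $L^2$ is at most $\sup|c|+o(1)$, and $\langle c^w(x,-ih\nabla)\varphi_h,\varphi_h\rangle\to c(x_0,\xi_0)$. The first gives
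\[
\limsup_{h\to0}Q(t_1)\le K^2 .
\]
At $t=0$, the smooth field $B_0$ contributes $o(1)$ to $Q$. The field $W^h$ consists of two conjugate packets, concentrated at $(x_0,\xi_0)$ and at $(x_0,-\xi_0)$, and both have polarization $\pm$. So the second fact gives
\[
\lim_{h\to0}Q(0)=\frac{\varepsilon^2}{16}\big(a(0,x_0,\xi_0)+a(0,x_0,-\xi_0)\big)>\frac{\varepsilon^2G^2}{16}=4K^2 .
\]
This contradicts Proposition \ref{prop:transport}. \qed

\noindent{\bf Proof of Theorem \ref{thm:generic}.} For $n\ge1$, let $\mathcal S_n\subset\X^s$ be the set of data which have a solution on $[0,1/n]$ bounded by $n$ in $H^s$. If a sequence in $\mathcal S_n$ converges, Lemma \ref{lem:diff} shows that the corresponding solutions converge in $C_tH^{\alpha/2}$. By interpolation and weak compactness, the limit is a solution with the same bound. So $\mathcal S_n$ is closed, and
\[
\mathcal M=\bigcup_{n\ge1}\partial\mathcal S_n
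\]
is meager.

If $U_0\notin\mathcal M$ has a solution, then it is an interior point of some $\mathcal S_n$. Theorem \ref{thm:ip}, applied with $\varepsilon\le1/n$ small enough, shows that it must satisfy \eqref{eq:W}. The converse is Theorem \ref{thm:wp}. \qed

\end{document}
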